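# A one-page proof that testing monotonicity needs polynomially many queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Belovs and Blais proved that adaptively testing monotonicity of an $n$-variable Boolean function takes $\tilde\Omega(n^{1/4})$ queries. We give a self-contained one-page proof, which also removes the logarithmic factors. In a separate section, we apply the same method to a deeper formula and obtain $\Omega(\sqrt n/\log^4 n)$. This is optimal up to logarithmic factors.

## 1. Introduction

A function $f:\{0,1\}^n\to\{0,1\}$ is *monotone* if $f(x)\le f(y)$ whenever $x\le y$ coordinatewise. It is *$\varepsilon$-far* from monotone if it differs from every monotone function on at least $\varepsilon 2^n$ points. An *$\varepsilon$-tester* is a randomized algorithm that queries $f$ adaptively. It must accept monotone functions and reject $\varepsilon$-far functions, each with probability at least $2/3$.

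**Known results.** Khot, Minzer and Safra [KMS] gave a non-adaptive tester with $\tilde O(\sqrt n/\varepsilon^2)$ queries. The polynomial lower bounds for adaptive testers are:

- $\tilde\Omega(n^{1/4})$ for a constant $\varepsilon$, by Belovs and Blais [BB];
- $\tilde\Omega(n^{1/3})$ for a constant $\varepsilon$, by Chen, Waingarten and Xie [CWX];
- $\Omega(n^{1/2-c})$ for every $c>0$, with $\varepsilon$ depending on $c$, by Chen, Chen, Cui, Pires and Stockwell [CCCPS].

**What is new.** Our main contribution is a short proof of the theorem of [BB], in the following log-free form.

**Theorem 1.** *There is an absolute constant $\varepsilon>0$ such that every $\varepsilon$-tester for monotonicity makes $\Omega(n^{1/4})$ queries.*

Section 2 is the entire proof. It uses only elementary probability.

For comparison, [BB] uses a noise-sensitivity theorem of Mossel and O'Donnell. It then compares two likelihoods through concentration bounds, a shifting injection and several double counts. The proofs in [CWX] and [CCCPS] give the tester a stronger oracle that reveals which random terms a query satisfies. They control what the tester learns about the terms query by query, discard bad transcripts, and compare likelihoods on the rest. These steps remain when their constructions are cut down to one level.

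We need none of these steps. We keep the ordinary one-bit oracle, so that one union bound over the whole decision tree lets us fix all the terms in advance. After that, the likelihood comparison is an exact equality of distributions.

Section 3, which is not needed for Theorem 1, extends the method to prove the following. To my knowledge this bound is new.

**Theorem 2.** *There is an absolute constant $\varepsilon>0$ such that every $\varepsilon$-tester for monotonicity makes $\Omega(\sqrt n/\log^4 n)$ queries.*

**Credit.** The random DNF is Talagrand's [T]. Its use for this problem is from [BB], as is the observation that distant points share a term with probability $o(2^{-q})$, where $q$ is the number of queries. Attaching an independent random function to each term is from [CWX]. The single secret coordinate and the notion of dangerous coordinates are from [CCCPS].

Throughout, $n$ is sufficiently large and $|x|$ is the Hamming weight of $x$.

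## 2. Proof of Theorem 1

Let $k=\lfloor\sqrt n\rfloor$ and $N=2^k$. Choose independently:

- terms $T_1,\dots,T_N$, each the AND of $k$ variables drawn uniformly with replacement;
- two fair bits $r_j(0),r_j(1)$ for each $j\in[N]$;
- a uniform secret coordinate $s\in[n]$.

Call $x$ *light* if $|x|\le n/2$. For light $x$, put

$$
f(x)=\bigvee_{j}\big(T_j(x)\wedge r_j(0)\big),\qquad
g(x)=\bigvee_{j}\big(T_j(x)\wedge r_j(x_s)\big).
$$

For all other $x$, put $f(x)=g(x)=1$. The function $f$ is monotone and does not depend on the choice of $s$. For every $x$,

$$
\Pr[T_j(x)=1]=\frac1N\Big(\frac{2|x|}{n}\Big)^k. \tag{1}
$$

**Step 1: $g$ is often far from monotone.** Fix $s$. Consider a hypercube edge $x<y$ in direction $s$ with $n/2-\sqrt n/4\le|x|<|y|\le n/2$. By (1), $\Pr[T_j(x)=1]\ge 1/(2N)$ and $\Pr[T_j(y)=1]\le 1/N$.

Suppose that $T_j(x)=1$, that $(r_j(0),r_j(1))=(1,0)$, and that $y$ satisfies no other term. Then $g(x)>g(y)$. These events are disjoint for different $j$, so

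$$
\Pr[g(x)>g(y)]\ \ge\ N\cdot\frac1{2N}\cdot\frac14\cdot\Big(1-\frac1N\Big)^{N-1}\ \ge\ \frac1{8e}.
$$

The edges considered are pairwise disjoint, and by the central limit theorem there are $\Omega(2^n)$ of them. A monotone function must differ from $g$ on an endpoint of each edge with $g(x)>g(y)$. So the expected relative distance of $g$ from monotone is at least $2\varepsilon$, for an absolute constant $\varepsilon>0$. Hence $g$ is $\varepsilon$-far with probability at least $\varepsilon$.

**Step 2: distant queries share no term.** Fix a deterministic decision tree $A$ of depth at most $q$, and let $d=2qn/k$. If light points $x,y$ differ in more than $d$ coordinates, then $2|x\wedge y|\le n-d$. By (1) applied to $x\wedge y$, they satisfy a common term with probability at most $(1-d/n)^k\le e^{-2q}$.

The whole tree contains fewer than $2^q$ queries, hence fewer than $4^q$ pairs. So, except with probability $(4/e^2)^q$, any two light queries of $A$ that satisfy a common term differ in at most $d$ coordinates. Fix terms with this property.

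**Step 3: each path misses the secret.** Consider a root-to-leaf path $\pi$ of $A$. Join two light queries on $\pi$ if they satisfy a common term. Call a coordinate *dangerous* if some joined pair differs in it. In that case, some edge of a fixed spanning forest of this graph also differs in it. The forest has fewer than $q$ edges, so at most $qd$ coordinates are dangerous.

Suppose $s$ is not dangerous. Then for each $j$, the light queries on $\pi$ that satisfy $T_j$ all have the same $s$-th bit, say $b_j$. So on the queries of $\pi$, the function $g$ is just $f$ with the bits $r_j(b_j)$ in place of the bits $r_j(0)$. These two families of bits have the same distribution, so $f$ and $g$ are equally likely to follow $\pi$. Averaging over $s$,

$$
\Pr[g\text{ follows }\pi]\ \ge\ (1-qd/n)\,\Pr[f\text{ follows }\pi].
$$

**Step 4: conclusion.** Summing over the accepting paths and averaging over the terms gives

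$$
\Pr[A\text{ accepts }f]-\Pr[A\text{ accepts }g]\ \le\ 2q^2/k+(4/e^2)^q. \tag{2}
$$

By averaging over its coins, (2) also holds for any randomized $q$-query algorithm. Take $q=\lfloor\sqrt{\varepsilon k/8}\rfloor=\Theta(n^{1/4})$. The right side of (2) is then at most $\varepsilon/4+o(1)$.

A constant number of repetitions reduces the error of any $\varepsilon$-tester to $\varepsilon/4$. By Step 1, the left side of (2) for the repeated tester is at least $(1-\varepsilon/4)-(1-\varepsilon+\varepsilon/4)=\varepsilon/2$. So the repeated tester makes more than $q$ queries, and the original tester makes $\Omega(n^{1/4})$. ∎

## 3. Extension: proof of Theorem 2

We keep the argument and change the formula. As in [CWX, CCCPS], we alternate levels of random constraints on the ones and on the zeros of $x$. Those papers require a unique active branch at each level, which loses a constant factor in $\varepsilon$ per level.

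We instead evaluate the whole random tree as a game. Its branching is tuned near the critical value $e$ for Poisson Galton–Watson games (see Holroyd and Martin [HM]; no result of theirs is used). This keeps $\varepsilon$ constant at logarithmic depth.

### 3.1 The functions

Put

$$
L=\lceil\log_2 n\rceil+2,\qquad k=\Big\lfloor\frac{\sqrt n}{9L^3}\Big\rfloor,\qquad
\tau_h=\Big(1+\frac1h\Big)^2,\qquad \lambda_h=\tau_he^{\tau_{h+1}}.
$$

Make the following random choices independently.

- Grow a tree with its root at level 1. A node at level $h<L$ has a Poisson number of children, with mean $\lambda_h2^k$. Nodes at level $L$ are *terminals*.
- Give each non-root node $k$ coordinates, drawn uniformly with replacement. A node at level $h$ is *open for $x$* if $x_i=h\bmod 2$ for each of its coordinates $i$.
- Give each terminal $v$ two bits $r_v(0),r_v(1)$, each equal to 1 with probability $e^{-\tau_L}$.
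- Choose a uniform $s\in[n]$.

At a terminal, let $G_v(x)=r_v(x_s)$. At any other node, let $G_v(x)=1$ if and only if no child $u$ that is open for $x$ has $G_u(x)=1$. Define $F_v$ in the same way, with $r_v(0)$ at the terminals. By induction, $F_v$ is nondecreasing at odd levels and nonincreasing at even levels.

Call $x$ *middle* if $\big||x|-n/2\big|\le\sqrt n$. On middle points, let $f=F_{\rm root}$ and $g=G_{\rm root}$. Set both functions to 0 below the middle layers and to 1 above them. Then $f$ is monotone.

### 3.2 Distance from monotone

**Lemma 3.** *For an absolute constant $\varepsilon>0$, the function $g$ is $\varepsilon$-far from monotone with probability at least $\varepsilon$.*

*Proof.* Fix $s$. For middle $x$ and a node $v$ at level $h$, write $\Pr[G_v(x)=1]=e^{-t_h(x)}$. We first show that

$$
1+2/h\ \le\ t_h(x)\ \le\ 5. \tag{3}
$$

We have $t_L=\tau_L$. For $h<L$, a child of $v$ is open for $x$ with probability $2^{-k}e^{\theta}$, where $|\theta|\le 3k/\sqrt n\le 1/(3L^3)$. Whether a child is open is independent of its value. So the number of open children of value 1 is Poisson, and its mean is

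$$
t_h=\lambda_he^{\theta}e^{-t_{h+1}}=\tau_he^{z},\qquad\text{where } z=\theta+\tau_{h+1}-t_{h+1}.
$$

Let $E_h=h^2|t_h-\tau_h|$. We claim, by downward induction from $E_L=0$, that

$$
E_h\le\sum_{j=h+1}^{L}\Big(\frac1{3L}+\frac1{j^2}\Big).
$$

This sum is at most $\frac13+\frac{\pi^2}6-1<1$. The induction hypothesis therefore gives $(h+1)^2|z|\le E_{h+1}+\frac1{3L}\le1$, and so

$$
E_h=(h+1)^2|e^z-1|\le(h+1)^2(|z|+z^2)\le E_{h+1}+\frac1{3L}+\frac1{(h+1)^2}.
$$

This proves the claim. Thus $|t_h-\tau_h|\le1/h^2$, which implies (3).

Next we show, again by downward induction, that for all middle $x,y$ with $x_s\ne y_s$ and $v$ at level $h$,

$$
\Pr[G_v(y)=0\mid G_v(x)=1]\ \ge\ \frac1{h+1}. \tag{4}
$$

At a terminal, the left side is $1-e^{-\tau_L}\ge1/2$. For $h<L$, consider two classes of children $u$ of $v$:

- (a) those open for $x$ with $G_u(x)=1$;
- (b) those open for $y$ with $G_u(y)=1$ and $G_u(x)=0$.

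The classes are disjoint, so their sizes are independent Poisson variables. By the induction hypothesis with $x$ and $y$ exchanged, and by (3), class (b) has mean size at least $t_h(y)/(h+2)\ge1/h$.

Now $G_v(x)=1$ exactly when class (a) is empty, and $G_v(y)=0$ whenever class (b) is nonempty. So the left side of (4) is at least $1-e^{-1/h}\ge1/(h+1)$.

By (3) and (4) at the root, every edge $x<y$ in direction $s$ with middle endpoints has $g(x)>g(y)$ with probability at least $e^{-5}/2$. There are $\Omega(2^n)$ such edges and they are disjoint. The lemma follows as in Step 1. ∎

### 3.3 Few coordinates are dangerous

With $\varepsilon$ from Lemma 3, put

$$
q=\Big\lfloor\frac{\varepsilon k}{40\ln n}\Big\rfloor=\Theta\Big(\frac{\sqrt n}{\log^4n}\Big),\qquad
W=\frac{5qn\ln n}{k}\le\frac{\varepsilon n}{8}.
$$

A point *reaches* a terminal if every non-root node on the path to that terminal, including the terminal, is open for it. Given a set $X$ of middle points, join two of them if they reach a common terminal. As before, a coordinate is *dangerous* for $X$ if some joined pair differs in it.

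**Lemma 4.** *Let $X$ be a fixed set of at most $q$ middle points. Except with probability $n^{-2q}$, at most $2W$ coordinates are dangerous for $X$.*

*Proof.* A *pattern* is an ordered rooted tree with all its leaves at level $L$, together with at most $q$ pairs of distinct points of $X$. Each pair is attached to a leaf, and each leaf receives at least one pair.

To specify a pattern, list its pairs from left to right. For consecutive pairs, record the level of the lowest common ancestor of their leaves. So the number of patterns is at most $\sum_{m=1}^q(q^2L)^m\le n^q$.

For a non-root node $v$ of a pattern, at level $h$, let $X_v$ be the set of points in the pairs attached at or below $v$. Define its *cost* by

$$
c_v=\frac n2+\sqrt n-\#\{i:\ x_i=h\bmod 2\text{ for all }x\in X_v\}.
$$

Since $X_v$ contains two distinct middle points, $c_v\ge1$. The cost of the pattern is $\sum_vc_v$. The pattern *occurs* if its tree embeds in the random tree, root to root, so that the image of each non-root $v$ is open for every point of $X_v$.

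*Expensive patterns do not occur.* A random node at the level of $v$ is open for all of $X_v$ with probability

$$
\Big(\frac{n/2+\sqrt n-c_v}{n}\Big)^k\le 2^{-k}\,e^{2k/\sqrt n}\,e^{-2kc_v/n}.
$$

A node with Poisson($\mu$) children has, in expectation, $\mu^j$ ordered $j$-tuples of distinct children. Also $\lambda_he^{2k/\sqrt n}\le64$, and a pattern has at most $q(L-1)$ non-root nodes. So the expected number of occurrences of a given pattern of cost at least $W$ is at most

$$
\prod_{v\ne{\rm root}}64\,e^{-2kc_v/n}\ \le\ 64^{q(L-1)}e^{-2kW/n}\ \le\ n^{7q}\,n^{-10q}.
$$

By the union bound, except with probability $n^{-2q}$, every pattern that occurs has cost less than $W$. Assume this from now on.

*Cheap patterns give few dangerous coordinates.* Take a spanning forest of the graph on $X$. If it has no edges, no coordinate is dangerous. Otherwise, attach each forest edge to a terminal reached by both its endpoints. The paths to these terminals form a pattern that occurs, so its cost is less than $W$. As in Step 3, every dangerous coordinate is one in which some attached pair differs.

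For a non-root node $v$ of this pattern, let $w_v$ be the total cost of $v$ and its descendants. Call $v$ *heavy* if it has level at least 3 and its parent $u$ satisfies $w_u\le2w_v$. Every root-to-leaf path contains a heavy node. Otherwise $w$ would more than double at each step up from level $L$ to level 2, and would exceed $2^{L-2}\ge n\ge W$.

Let $v$ be heavy, with parent $u$. Their levels have opposite parity, and $X_v\subseteq X_u$. So the points of $X_v$ all take one value on at least $n/2-c_v$ coordinates, and all take the other value on at least $n/2-c_u$ coordinates. The number of coordinates on which they do not all agree is therefore at most

$$
c_u+c_v\le w_u\le2w_v.
$$

Take the first heavy node on each root-to-leaf path. The subtrees of these nodes are disjoint, and together they contain all the attached pairs. Summing the last bound over these nodes shows that at most $2W$ coordinates are dangerous. ∎

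### 3.4 Conclusion

Fix a deterministic decision tree $A$ of depth at most $q$. Apply Lemma 4 to the middle queries on each of its at most $2^q$ paths. Except with probability $2^qn^{-2q}=o(1)$, every path has at most $2W\le\varepsilon n/4$ dangerous coordinates. Fix an outcome of the random tree and its coordinates with this property.

For middle $x$, the value $g(x)$ depends only on the bits $r_v(x_s)$ at the terminals that $x$ reaches. If $s$ is not dangerous for a path $\pi$, then the middle queries on $\pi$ that reach any one terminal agree in coordinate $s$. Exactly as in Step 3, $f$ and $g$ are then equally likely to follow $\pi$. Averaging over $s$ and summing over the accepting paths gives

$$
\Pr[A\text{ accepts }f]-\Pr[A\text{ accepts }g]\le\varepsilon/4+o(1).
$$

By Lemma 3 and the argument of Step 4, every $\varepsilon$-tester makes $\Omega(q)=\Omega(\sqrt n/\log^4n)$ queries. ∎
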